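\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}

\title{Posted Prices without Priors:\\
A Constant-Factor Auction for Gross Substitutes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A posted-price auction lets bidders come one at a time and buy their favorite
bundle among the items on offer. Such auctions are obviously strategy-proof and
can run online. They achieve a constant fraction of the optimal welfare when the
distributions of the valuations are known. When prices must be learned from the
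bidders themselves, constant ratios are known for special classes such as
additive and unit-demand valuations.

We consider the full class of gross substitutes valuations. The best previous
prior-free ratio for this class, $O(\log\log m)$ for $m$ items, is inherited from
larger classes.

We give a randomized prior-free posted-price auction with a constant ratio. It is
obviously strategy-proof and uses polynomial time and communication. It also
yields constant-competitive truthful mechanisms for random arrival order, and for
a known order with a single sample per bidder. The auction refines its prices on
samples of geometrically increasing size. The main observation is that, under
substitutes, a sample facing reduced supply bounds the competition for an item
in a random population of half its size.
\end{abstract}

\section{Introduction}

A combinatorial auction has a set $M$ of $m$ items and a set $N$ of $n$ bidders.
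Bidder $i$ has a private monotone valuation $v_i:2^M\to\mathbb R_{\ge0}$ with
$v_i(\emptyset)=0$, and her utility is her value minus her payment. The
\emph{welfare} of an allocation is the sum of the bidders' values, and $\OPT$
denotes its maximum. A mechanism has \emph{ratio} $\alpha$ if its expected welfare
is at least $\OPT/\alpha$ on every instance.

A valuation satisfies \emph{gross substitutes} (GS) \cite{KC82} if, for all price
vectors $p\le p'$ and every bundle $S$ that maximizes utility at $p$, some bundle
that maximizes utility at $p'$ contains $\{j\in S: p_j=p'_j\}$. The class includes
additive and unit-demand valuations, decreasing marginal values for identical
items, assignment valuations, and weighted matroid rank functions. For GS bidders
the optimal allocation and the VCG payments can be computed in polynomial time.
But VCG cannot serve bidders online. Moreover, exact welfare maximization in
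dominant strategies requires exponential communication \cite{DRV22}; see
\cite{Qiu26} for further work on this barrier.

A stronger incentive property is \emph{obvious strategy-proofness} (OSP)
\cite{Li17}: whenever a bidder moves, the worst outcome of following her
prescribed strategy is at least as good as the best outcome of deviating.
Deterministic OSP mechanisms cannot beat ratio $\min\{m,n\}$, even for additive or
unit-demand bidders \cite{Ron24}. Ron and Schoepflin \cite{RS25} showed that
\emph{universally} OSP mechanisms, that is, distributions over deterministic ones,
do much better. They obtained ratio $4$ for additive bidders, $e$ for unit-demand
bidders, and $400$ for identical items with decreasing marginal values. They also
proved a lower bound of $8/7$, and asked whether a constant ratio is possible for
more general complement-free valuations.

The main tool for richer classes is posted prices. With known distributions,
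Feldman, Gravin, and Lucier \cite{FGL15} obtain ratio $2$ for XOS valuations, a
class that contains the submodular and hence the GS valuations. Without priors,
one sets aside some random bidders and learns prices from them. This approach gave
ratio $O(\log^2m)$ \cite{DNS06}, which was later improved to $O(\log m)$
\cite{KV12}, $O(\sqrt{\log m})$ \cite{Dob16}, $O((\log\log m)^3)$ \cite{AS19}, and
$O((\log\log m)^2)$ \cite{AKS21}. Recent work of Rubinstein and Singla \cite{RS26}
reduces it to $O(\log\log m)$.

The same gap appears online. For unit-demand bidders there are
constant-competitive truthful mechanisms with random arrivals \cite{Rei19} and
with one sample from each bidder's distribution \cite{CDF22}. Feldman et
al.~\cite{FMMR25} describe this case as the frontier for truthful combinatorial
secretary mechanisms. For XOS bidders, a single sample gives a constant ratio if
incentives are ignored \cite{DKL24}. The known truthful constant-ratio mechanisms
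use polynomially many samples \cite{DKL24} or $O(\log\log m)$ samples \cite{RS26}.

These results leave open whether the dependence on $m$ can be removed for gross
substitutes, in any of the three models: OSP, random order, or single sample.

\subsection*{Contributions overview and organization}

We remove it in all three, with one mechanism.

\begin{theorem}\label{main:thm}
For gross substitutes bidders there is a randomized sequential posted-price
mechanism whose ratio is an absolute constant. It is universally OSP and
individually rational, makes no payments to bidders, and runs in polynomial time
with value queries. The same ratio is achieved by a universally truthful online
mechanism in each of the following models:
\begin{enumerate}
\item[(a)] The valuations are arbitrary, $n$ is known, and the bidders arrive in
uniformly random order.
\item[(b)] The bidders arrive in a known order, their valuations are drawn
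independently from unknown distributions, and we have one sample from each
distribution. Here the benchmark is $\E[\OPT]$.
\end{enumerate}
\end{theorem}

Our proof gives the constant $10^8$, which we have not tried to optimize. The
theorem answers the question of \cite{RS25} for gross substitutes. It does not
answer it for all submodular valuations.

The mechanism gives each item one price and offers it to a random subset of the
bidders. To choose the price we learn a \emph{threshold} with two properties: few
bidders want the item at that price, and it is not far above the item's
contribution to $\OPT$. The difficulty is that demand for an item depends on which
other items have sold out. A sample may show no interest in an item for which the
full population competes heavily.

We show that a sample can still predict, in one direction, a population of
\emph{half} its size, provided the sample is simulated with fewer items. We can
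thus use a very small sample by splitting the population into many groups, each
with its own items. The resulting thresholds may be too high by a large factor
$2^D$. But guessing among $D$ powers of two costs only a factor $D$, which lets a
sample twice as large obtain better thresholds. The number of stages grows with
$m$. Their sample sizes and error probabilities form geometric series, so the
total loss is constant.

Section~\ref{env:sec} isolates the properties of demand that we need.
Section~\ref{runs:sec} derives comparison lemmas for sequential sales, and
Section~\ref{sampling:sec} proves a sampling inequality.
Sections~\ref{mech:sec} and~\ref{analysis:sec} present and analyze the mechanism,
and Section~\ref{impl:sec} completes the proof of Theorem~\ref{main:thm}.
Section~\ref{concave:sec} extends the result to concave functions of additive
valuations, which need not be GS. We conclude in Section~\ref{conclu:sec}.

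Several ingredients come from earlier work. Refining prices on successive samples
is used in \cite{AS19}, offering items at random is used in \cite{KV12}, and our
final accounting of revenue and utility follows \cite{FGL15}. All logarithms are
base $2$.

\section{Envelopes of demand}\label{env:sec}

Prices lie in a grid $P=\{p_02^\ell:\ell=0,1,\dots\}$, where $p_0>0$. A
\emph{menu} $R$ is a set of items, each with a price $p_j\in P$. We write
$R+(j,x)$ for $R$ with a new item $j$ at price $x$, and $p(S)=\sum_{j\in S}p_j$.

\begin{definition}
Let $\gamma\ge1$. A \emph{$\gamma$-envelope} for a valuation $v$ is a rule that
selects a subset $C(R)$ of every menu $R$, such that:
\begin{enumerate}
\item[(E1)] $C(R)$ contains a bundle that maximizes $v(S)-p(S)$ over
$S\subseteq R$. Every $j\in C(R)$ has $p_j<v(\{j\})$.
\item[(E2)] A selected item stays selected when other items are removed from the
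menu, and when its own price is lowered.
\item[(E3)] Removing an unselected item does not change the selection.
\item[(E4)] For $j\in C(R)$, let $b_j(R)$ be the highest price in $P$ at which $j$
is selected, with the other prices fixed. Then
$\sum_{j\in C(R)}b_j(R)\le\gamma\,v(C(R))$.
\end{enumerate}
We say that $v$ \emph{has $\gamma$-envelopes} if such a rule exists for every
$p_0>0$.
\end{definition}

The first part of (E2) and condition (E3) are the substitutes and irrelevance
conditions of matching with contracts \cite{HM05,AS13}.

We use two standard facts. GS valuations are submodular \cite{GS99}. Also, a
utility-maximizing bundle of a GS valuation is found by the greedy algorithm,
which repeatedly adds an item of largest positive marginal utility (see
\cite{PL17}).

\begin{lemma}\label{gs:lemma}
Every GS valuation has $1$-envelopes, computable with $O(m^2)$ value queries.
\end{lemma}
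\begin{proof}
Number the items $1,\dots,m$. Let $C(R)$ be the utility-maximizing bundle $S$ with
the smallest $\sum_{j\in S}2^j$. This is the unique demanded bundle at prices
$p_j+\varepsilon2^j$ for all small enough $\varepsilon>0$, so the greedy algorithm
finds it with a symbolic $\varepsilon$. By the tie-breaking rule and
submodularity, each $j\in S$ satisfies
\begin{equation}\label{marginal:eq}
p_j<v(S)-v(S\setminus\{j\})\le v(\{j\}).
\end{equation}
This gives (E1), and (E3) is immediate. Removing an item is equivalent to raising
its price above $v(M)$. The GS condition at the perturbed prices therefore gives
the first part of (E2).

Changing $p_j$ shifts the utilities of all bundles containing $j$ by the same
amount. Hence $S$ remains the selection when $p_j$ is lowered, which completes
(E2). For the same reason, $S$ is the selection at every price at which $j$ is
selected. Applying \eqref{marginal:eq} at that price gives
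$b_j(R)<v(S)-v(S\setminus\{j\})$. These marginal values sum to at most $v(S)$ by
submodularity, which gives (E4).
\end{proof}

From now on each $v_i$ is submodular and has a $\gamma$-envelope $C_i$. Bidders
are visited in a fixed order.

\section{Markets and runs}\label{runs:sec}

A \emph{market} $Z$ specifies an \emph{offer} for each item $j$, consisting of a
price $p_j\in P$ and an \emph{access set} $X_j\subseteq N$. To \emph{withdraw} $j$
is to set $X_j=\emptyset$.

Let $W\subseteq N$. In the \emph{sale} of $Z$ to $W$, the bidders of $W$ are
visited in order. The menu $R$ of bidder $i$ consists of the remaining items $j$
with $i\in X_j$. She buys a utility-maximizing bundle, breaking ties so that it
lies in $C_i(R)$. The \emph{run} $(Z,W)$ is the same process, except that she
removes all of $C_i(R)$. For the envelopes of Lemma~\ref{gs:lemma}, the sale and
the run coincide.

Fix an item $j$, and let $R_i$ be the menu of $i\in W$ in the run in which $j$ is
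withdrawn from $Z$. We say that $i$ \emph{wants $j$ at price $x$} in $(Z,W)$ if
\[
j\in C_i\bigl(R_i+(j,x)\bigr).
\]
This does not depend on the offer for $j$. By (E2), a bidder who wants $j$ at some
price wants it at all lower prices.

\begin{lemma}\label{mono:lemma}
Let $W,W'\subseteq N$. Let $Z'$ be obtained from $Z$ by withdrawing some items,
including all items accessible to a bidder in $W\setminus W'$. If $i\in W\cap W'$
wants $j$ at price $x$ in $(Z,W)$, then she also does in $(Z',W')$.
\end{lemma}
\begin{proof}
Withdraw $j$ from both markets and advance the two runs together. We claim that
the set $U'$ of items that are neither withdrawn nor removed in the second run is
always contained in the corresponding set $U$ of the first. This holds initially.
A bidder in $W\setminus W'$ has no access to $U'$, and a bidder in
$W'\setminus W$ only shrinks $U'$. A bidder in both sets sees menus
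$R'\subseteq R$. By (E2), every item of $R'$ that she removes in the first run is
also removed in the second. This proves the claim. In particular the menu of $i$
is smaller in the second run, and (E2) gives the lemma.
\end{proof}

\begin{lemma}\label{first:lemma}
\emph{(a)} In the run $(Z,W)$, item $j$ is removed by the first bidder
$i\in X_j\cap W$ who wants it at price $p_j$, and her menu is $R_i+(j,p_j)$. If
there is no such bidder, $j$ is not removed.

\emph{(b)} An item that has not yet been removed in the run has not yet been sold
in the sale.
\end{lemma}
\begin{proof}
(a) Until $j$ is selected, (E3) shows that the run agrees with the run in which
$j$ is withdrawn.

(b) We use induction on the bidders. A bidder's menu $R$ in the sale contains her
menu $R'$ in the run. If she buys an item of $R'$, then it is in $C_i(R)$, and
hence in $C_i(R')$ by (E2).
\end{proof}

\section{A sampling inequality}\label{sampling:sec}

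Let $\mu_\rho$ be the distribution of a subset of a finite ground set that
contains each element independently with probability $\rho$. The next lemma says
that a sample almost contains a member of any family that is not too rare at half
the sampling rate. It is an instance of Talagrand's one-sided inequalities for the
two-point space \cite[Section~2.3]{Tal95}. We include a proof by tensorization, in
the manner of Maurey \cite{Mau91}.

\begin{lemma}\label{cover:lemma}
Let $\rho\le1/2$ and $\mu_\rho(\cF)\ge\eta>0$. For $S\sim\mu_{2\rho}$ and $g\ge0$,
\[
\Pr\bigl[\,|W\setminus S|>g\text{ for all }W\in\cF\,\bigr]\le2^{-g}/\eta .
\]
\end{lemma}
\begin{proof}
We show that if $f,h\ge0$ satisfy $f(W)h(S)\le2^{|W\setminus S|}$ for all $W,S$,
then $\E_{\mu_\rho}[f]\,\E_{\mu_{2\rho}}[h]\le1$. The lemma follows by taking $f$
to be the indicator of $\cF$, and $h$ to be $2^g$ times the indicator of the event
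in the statement.

We use induction on the size of the ground set. The empty case is trivial. For
$a,b\in\{0,1\}$, let $f_a$ and $h_b$ be the expectations of $f$ and $h$ given that
the indicator of the last element is $a$ and $b$, respectively. The induction
hypothesis, applied after dividing by $2^{a(1-b)}$, gives $f_ah_b\le2^{a(1-b)}$.
So $y=f_1h_0$ is at most $2$, and the other three products are at most $1$. If
$y\le1$ we are done. Otherwise $f_0h_1=(f_0h_0)(f_1h_1)/y\le1/y$, and
\begin{align*}
\E[f]\,\E[h]&\le1+\rho(1-2\rho)(y-1)-2\rho(1-\rho)(1-1/y)\\
&=1+\rho(y-1)\Bigl(1-2\rho-\frac{2(1-\rho)}{y}\Bigr)\le1,
\end{align*}
where the last step uses $y\le2$.
\end{proof}

\section{The mechanism}\label{mech:sec}

The stages are numbered downward, $t=T,\dots,0$. Stages $t\ge1$ compute thresholds
$\tau^t_j\in P$, and stage $0$ is the sale.

\subsection{Parameters}

Let $T=\lceil(\log 2m)^{1/3}\rceil$, $\Delta=100+2\lceil\log\gamma\rceil$, and
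$L_0=\theta_0=1$. For $t\ge1$ we use the following values. They do not depend on
$n$ or $m$.
\begin{center}
\begin{tabular}{l|l}
\hline
Parameter & Role\\
\hline
$\delta_t=2^{-t-5}$ & sampling rate and error probability\\
$K_t=2/\delta_t$ & number of colors\\
$L_t=4L_{t-1}/\delta_t^3$ & number of simulated markets\\
$g_t=\log L_t$ & competitors tolerated in one color\\
$G_t=K_tg_t$ & competitors tolerated in total\\
$\theta_t=\theta_{t-1}/(2K_tL_t)$ & fraction of items kept in a simulation\\
$D_t=\Delta t^3$ & number of candidate prices\\
\hline
\end{tabular}
\end{center}
Note that $\sum_{t\ge1}\delta_t=1/32$, $g_1=20$, and $G_1=2560$.

\begin{lemma}\label{param:lemma}
For $t\ge1$ we have $g_t\le20t^2$ and
$2^{D_t}\ge64\gamma L_tD_{t+1}G_{t+1}/(\theta_t\delta_t)$. Moreover,
$2^{D_T}\ge8m/\delta_T$.
\end{lemma}
\begin{proof}
With $g_0=0$ we have $g_t=g_{t-1}+3t+17$, so $g_t\le20t^2$. It follows that
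\[
\log\frac1{\theta_t}=\sum_{s=1}^t(s+7+g_s)\le28t^3,\qquad
\log G_{t+1}\le3t+12,\qquad \log D_{t+1}\le\log\Delta+3t .
\]
The logarithm of $64\gamma L_tD_{t+1}G_{t+1}/(\theta_t\delta_t)$ is thus at most
\[
23+7t+20t^2+28t^3+\log\gamma+\log\Delta
\le(78+\log\gamma+\log\Delta)\,t^3\le\Delta t^3 .
\]
Finally, $\log(8m/\delta_T)=\log m+T+8\le10T^3\le D_T$.
\end{proof}

\subsection{Random markets}

We define distributions $\cM_T,\dots,\cM_0$ over markets. In $\cM_T$ all items are
withdrawn. Given $\cM_t$ and the thresholds $\tau^t$, a market from $\cM_{t-1}$ is
drawn as follows. Draw $Z\sim\cM_t$, and give each bidder an independent uniform
color in $\{1,\dots,K_t\}$. Then, independently for each item $j$, toss a fair coin
to choose one of two options.
\begin{itemize}
\item \emph{Inherited offer.} The item draws a uniform color in $\{1,\dots,K_t\}$.
It keeps its price from $Z$, and its access set in $Z$ is restricted to the
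bidders of that color.
\item \emph{Fresh offer.} The price is $\max\{p_0,\tau_j^t/2^d\}$, where $d$ is
uniform in $\{0,\dots,D_t-1\}$. Each bidder gets access independently with
probability $1/(2G_t)$.
\end{itemize}
We call the possible fresh prices the \emph{ladder} of $\tau^t_j$. They are
consecutive points of $P$, and the highest is $\tau_j^t$. We write $\cM_t^\theta$
for $\cM_t$ followed by withdrawing each item independently with probability
$1-\theta$.

\begin{lemma}\label{thin:lemma}
Let $Q,S\subseteq N$ be disjoint, with $|Q|\le g$. From $Z\sim\cM_t^\theta$ we can
obtain a market $Z'$ by withdrawing items, including all items accessible to $Q$,
so that $Z'$ restricted to the bidders in $S$ is distributed as
$\cM_t^{\theta2^{-g}}$ restricted to $S$.
\end{lemma}
\begin{proof}
Every nonempty access set descends from a single fresh offer, made with some
probability $1/(2G_s)$. We can therefore generate $Z$ by using $1/G_s$ in all
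fresh offers, and at the end keeping the access of $i$ to $j$ only if an
independent fair coin $c_{ij}$ shows heads. Withdraw every item $j$ for which
$c_{ij}$ shows heads for some $i\in Q$. Each item survives this step independently
with probability $2^{-|Q|}$, and the coins involved are independent of $Z$
restricted to $S$. Further independent withdrawals reduce the survival probability
to $2^{-g}$.
\end{proof}

\subsection{The algorithm}

The mechanism is Algorithm~\ref{mech:alg}. Step 1 handles instances with very few
interested bidders. The test in Step 3(b) serves only to keep the range of prices
polynomial.

\begin{algorithm}[ht]
\caption{The posted-price mechanism}\label{mech:alg}
\begin{enumerate}
\item Put each bidder in $S_*$ independently with probability $1/2$, and let
$N_T=N\setminus S_*$. With probability $1/2$, offer the bundle $M$ for free to the
bidders of $N_T$ in order, give it to the first with $v_i(M)>0$, and stop.
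\item Let $V$ be the largest value $v_i(\{j\})$ over $i\in S_*$ and $j\in M$, with
$V=0$ if $S_*$ is empty. If $V=0$, stop. Set $p_0=V/(32m)$.
\item For $t=T,\dots,1$:
\begin{enumerate}
\item Put each bidder of $N_t$ in $S_t$ independently with probability $\delta_t$.
Let $N_{t-1}=N_t\setminus S_t$.
\item If $v_i(\{j\})>V$ for some $i\in S_t$ and $j\in M$, stop.
\item Draw $L_t$ independent markets $Z$ from $\cM_t^{\theta_t}$. For each item
$j$, let $\tau^t_j$ be the smallest price in $P$ that exceeds every price at which
$j$ is wanted in any of the runs $(Z,S_t)$.
\end{enumerate}
\item Draw $Z\sim\cM_0$ and conduct the sale of $Z$ to $N_0$.
\end{enumerate}
\end{algorithm}

The runs in Step 3 are simulations. Bidders in $S_*,S_T,\dots,S_1$ receive nothing
and pay nothing.

\begin{theorem}\label{general:thm}
If all valuations are submodular and have $\gamma$-envelopes, then
Algorithm~\ref{mech:alg} has ratio at most $10^6\Delta$.
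\end{theorem}

\section{Welfare analysis}\label{analysis:sec}

We analyze Steps 3 and 4 as if the test in Step 3(b) were absent, and account for
that test at the end. Until Section~\ref{sale:sec}, we fix a set $S_*$ with $V>0$.

The \emph{runs of stage $t$} are the $L_t$ runs $(Z,S_t)$ if $t\ge1$, and the
single run $(Z,N_0)$ if $t=0$. In both cases $Z\sim\cM_t^{\theta_t}$. For $t<T$,
item $j$ is \emph{crowded} in a run of stage $t$ if more than $G_{t+1}$ bidders
want it at price $\tau_j^{t+1}$.

\subsection{The thresholds exclude most competitors}

\begin{lemma}\label{few:lemma}
Fix $1\le t\le T$ and an item $j$, and condition on everything that happens before
$S_t$ is drawn. With probability at least $1-2\delta_t$, the thresholds computed
at stage $t$ satisfy
\[
\Pr_{Z\sim\cM_{t-1}^{\theta_{t-1}}}
\bigl[\text{more than $G_t$ bidders want $j$ at price $\tau_j^t$ in $(Z,N_t)$}\bigr]
\le\frac{\delta_t}{L_{t-1}} .
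\]
\end{lemma}
\begin{proof}
The conditioning fixes the set $N_t$ and the distribution $\cM_t$. Put
\[
\rho=\frac1{K_t}=\frac{\delta_t}2,\qquad
\theta=\frac{\theta_{t-1}}{2K_t},\qquad \eta=\frac1{\delta_tL_t}.
\]
For $W\subseteq N_t$ and $x\in P$, let
\[
\pi(W,x)=\Pr_{Z\sim\cM_t^\theta}
\bigl[\text{more than $g_t$ bidders want $j$ at price $x$ in $(Z,W)$}\bigr].
\]
Call $x$ \emph{congested} if $\E_{W\sim\mu_\rho}[\pi(W,x)]>2\eta$, where the ground
set is $N_t$. This notion does not depend on $S_t$.

We first show that $\tau_j^t$ is congested with probability at most $2\delta_t$.
We may assume that some price is congested. By (E1) there is a largest one, $x^*$.
The family $\cF=\{W:\pi(W,x^*)\ge\eta\}$ has $\mu_\rho(\cF)\ge\eta$. Since
$S_t\sim\mu_{2\rho}$, Lemma~\ref{cover:lemma} shows that, except with probability
$2^{-g_t}/\eta=\delta_t$, some $W\in\cF$ has $|W\setminus S_t|\le g_t$. Fix such
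sets $S_t$ and $W$.

Draw $Z\sim\cM_t^\theta$, and obtain $Z'$ from Lemma~\ref{thin:lemma} with
$Q=W\setminus S_t$, $S=S_t$, and $g=g_t$. With probability at least $\eta$, more
than $g_t$ bidders want $j$ at price $x^*$ in $(Z,W)$. One of them must belong to
$S_t$. By Lemma~\ref{mono:lemma}, she also wants $j$ at price $x^*$ in $(Z',S_t)$.
Since $\theta2^{-g_t}=\theta_t$, the run $(Z',S_t)$ has the distribution of a run
of stage $t$. Therefore the probability that $j$ is wanted at price $x^*$ in none
of the $L_t$ runs is at most
\[
(1-\eta)^{L_t}\le e^{-1/\delta_t}\le\delta_t .
\]
Otherwise $\tau_j^t>x^*$, so $\tau_j^t$ is not congested.

Now fix thresholds $\tau^t$ with $\tau_j^t$ not congested, and draw
$Z\sim\cM_{t-1}^{\theta_{t-1}}$. For a color $c$, let $W_c$ be the bidders of
$N_t$ with that color. Let $Z_c$ be obtained from $Z$ by withdrawing all items
except those with an inherited offer of color $c$. Then $W_c\sim\mu_\rho$. Given
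$W_c$, the market $Z_c$ restricted to $W_c$ is distributed as $\cM_t^\theta$
restricted to $W_c$. Hence, except with probability $2\eta$, at most $g_t$ bidders
want $j$ at price $\tau_j^t$ in $(Z_c,W_c)$.

No item of $Z_c$ is accessible to $N_t\setminus W_c$. So by
Lemma~\ref{mono:lemma}, a bidder of $W_c$ who wants $j$ at price $\tau_j^t$ in
$(Z,N_t)$ also does in $(Z_c,W_c)$. A union bound over the colors bounds the
probability in the statement by $2\eta K_t=\delta_t/L_{t-1}$.
\end{proof}

\begin{corollary}\label{crowd:coro}
For $0\le t<T$, the probability that $j$ is crowded in some run of stage $t$ is at
most $3\delta_{t+1}$.
\end{corollary}
\begin{proof}
The bidders in these runs form a subset of $N_{t+1}$. By Lemma~\ref{mono:lemma},
replacing this subset by $N_{t+1}$ can only increase the number of bidders who
want $j$. Apply Lemma~\ref{few:lemma} at stage $t+1$ and take a union bound over
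the $L_t$ markets.
\end{proof}

When an item is not crowded, its fresh offer has a good chance of reaching any
given bidder.

\begin{lemma}\label{reach:lemma}
Consider a run of stage $t<T$. Condition on the earlier stages, the set of bidders
in the run, and the offers for all items other than $j$. Suppose that $j$ is not
crowded. Let $i$ be a bidder in the run and $x$ a price on the ladder of
$\tau_j^{t+1}$. Then with probability at least
\[
\kappa_t=\frac{\theta_t}{8D_{t+1}G_{t+1}}
\]
we have $p_j=x$ and $i\in X_j$, and $X_j$ contains no other bidder who wants $j$ at
price $\tau_j^{t+1}$.
\end{lemma}
\begin{proof}
The conditioning determines who wants $j$ at each price. It is independent of
whether $j$ is kept and gets a fresh offer, and of that offer. The item is kept,
is fresh, and has price $x$ with probability at least $\theta_t/(2D_{t+1})$. Bidder
$i$ then has access with probability $1/(2G_{t+1})$. There are at most $G_{t+1}$
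other bidders to exclude, and all of them lack access with probability at least
$1/2$.
\end{proof}

\subsection{The thresholds are not too high}

Fix an optimal allocation $(O_i)_{i\in N}$ of all items, and call $i$ the
\emph{owner} of the items in $O_i$. Order each $O_i$ arbitrarily, and let $q_j$ be
the marginal value of $j$ to its owner, given the items of $O_i$ that precede it.
By submodularity,
\begin{equation}\label{support:eq}
\sum_{j\in M}q_j=\OPT,\qquad
v_i(S)\ge\sum_{j\in S}q_j\quad\text{for all }S\subseteq O_i .
\end{equation}
Let $J=\{j:q_j\ge2p_0\}$. An item $j\in J$ is \emph{overpriced at stage $t$} if
$\tau_j^t>2^{D_t-2}q_j$. We record two consequences of this definition.
\begin{itemize}
\item If $j$ is not overpriced, the lowest price on the ladder of $\tau_j^t$ is at
most $q_j/2$.
\item If $j$ is overpriced, then $\tau_j^t>p_0$. So in some run of stage $t$ it is
wanted at the price $\tau_j^t/2>2^{D_t-3}q_j$.
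\end{itemize}
Let $\cE_{j,T}$ be the event that $j$ is overpriced at stage $T$. For
$1\le t<T$, let $\cE_{j,t}$ be the event that $j$ is overpriced at stage $t$, is
not overpriced at stage $t+1$, and is not crowded in any run of stage $t$.

\begin{lemma}\label{over:lemma}
For $1\le t\le T$, we have $\sum_{j\in J}q_j\Pr[\cE_{j,t}]\le\delta_t\OPT$.
\end{lemma}
\begin{proof}
By (E1), no item is wanted at a price above $\OPT$. An item that is overpriced at
stage $T$ therefore has $q_j\le2^{3-D_T}\OPT$. Summing over the items and using
Lemma~\ref{param:lemma} proves the case $t=T$.

Let $t<T$. Condition on the earlier stages and on $S_t$. Let $J'$ be the items of
$J$ that are not overpriced at stage $t+1$. Consider one run of stage $t$, and let
$\beta_j$ be the highest price at which $j$ is wanted in it, or $0$ if there is
none. For $j\in J'$, let $A_j$ be the event that $\beta_j>2^{D_t-3}q_j$ and $j$ is
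not crowded. This event and the value $\beta_j$ are determined by the offers for
the other items.

Fix those offers so that $A_j$ holds. The price $x=\min\{\beta_j,\tau_j^{t+1}\}$ is
on the ladder of $\tau_j^{t+1}$, because $\beta_j>q_j$ and $j\in J'$. Apply
Lemma~\ref{reach:lemma} to $x$ and to a bidder $i$ who wants $j$ at price
$\beta_j$. Suppose that the event of that lemma occurs, and use
Lemma~\ref{first:lemma}(a). If $x=\beta_j$, then $j$ is removed by some bidder who
wants it at price $\beta_j$. If $x=\tau_j^{t+1}<\beta_j$, then $i$ is the only
bidder in $X_j$ who wants $j$ at price $x$, and she removes it. In both cases $j$
is removed from a menu $R$ with $b_j(R)\ge\beta_j$.

The sets removed by different bidders are disjoint. By (E4), the sum of $b_j(R)$
over all removed items is thus at most $\gamma\OPT$ in every run. Taking
expectations gives
\[
\sum_{j\in J'}\Pr[A_j]\;\kappa_t\,2^{D_t-3}q_j\le\gamma\OPT .
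\]
The event $\cE_{j,t}$ implies that $j\in J'$ and that $A_j$ holds in one of the
$L_t$ runs. Hence
\[
\sum_{j\in J}q_j\Pr[\cE_{j,t}]
\le\frac{8\gamma L_t}{\kappa_t2^{D_t}}\,\OPT
=\frac{64\gamma L_tD_{t+1}G_{t+1}}{\theta_t2^{D_t}}\,\OPT\le\delta_t\OPT,
\]
by Lemma~\ref{param:lemma}.
\end{proof}

\subsection{The sale}\label{sale:sec}

\begin{proof}[Proof of Theorem~\ref{general:thm}]
Assume $\OPT>0$. Suppose first that at most three bidders have $v_i(M)>0$. One of
them has $v_i(M)\ge\OPT/3$. With probability at least $1/8$ she is the only one of
them outside $S_*$. Step 1 therefore yields expected welfare at least $\OPT/48$.

Now suppose that at least four bidders have $v_i(M)>0$. By submodularity, each of
them has positive value for some single item. Condition on continuing past Step 1,
which has probability $1/2$ independently of $S_*$. Call an item $j$ \emph{good} if
none of the events below occurs. Next to each event is a bound on its probability
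when $j$ is chosen independently with probability $q_j/\OPT$. The events involving
prices are considered only when $V>0$.
\begin{center}
\begin{tabular}{l|l}
\hline
Event & Probability at most\\
\hline
$V=0$ & $1/16$\\
the test in Step 3(b) would stop the mechanism & $1/32$\\
$j\notin J$ & $1/16$\\
the owner of $j$ is not in $N_0$ & $1/2+1/32$\\
$j$ is crowded in some run of some stage & $3/32$\\
$\cE_{j,t}$ occurs for some $t$ & $1/32$\\
\hline
\end{tabular}
\end{center}
For the second row, rank the bidders by their largest value for a single item.
Each bidder independently lands in $S_*$ with probability $1/2$ and in
$\bigcup_tS_t$ with probability at most $1/64$. The test can stop the mechanism
only if the highest-ranked sampled bidder is outside $S_*$, which has probability
at most $1/32$. The third row holds because $2p_0m=V/16\le\OPT/16$. The last two
rows are Corollary~\ref{crowd:coro} and Lemma~\ref{over:lemma}. The bounds sum to
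$13/16$, so
\begin{equation}\label{good:eq}
\sum_jq_j\Pr[j\text{ is good}]\ge\tfrac3{16}\OPT .
\end{equation}

By downward induction on $t$, a good item is not overpriced at any stage. In
particular, the ladder of $\tau_j^1$ has a largest price $x_j$ with
$x_j\le q_j/2$. Either $x_j=\tau_j^1$, or $2x_j$ is on the ladder and so
$x_j>q_j/4$.

Call $j$ \emph{lucky} if it is good and, in the run of stage $0$, the event of
Lemma~\ref{reach:lemma} occurs for its owner and the price $x_j$. Whether $j$ is
good does not depend on its offer at stage $0$. So
$\Pr[j\text{ is lucky}]\ge\kappa_0\Pr[j\text{ is good}]$.

Suppose a lucky item is sold before its owner's turn. By Lemma~\ref{first:lemma}
this is impossible when $x_j=\tau_j^1$, so the item brings revenue $x_j>q_j/4$.
Every other lucky item is on its owner's menu at price at most $q_j/2$. By
\eqref{support:eq}, each bidder's utility is at least the sum of $q_j/2$ over the
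items of this second kind that she owns. Welfare is revenue plus total utility, so
it is at least $\frac14\sum_{j\text{ lucky}}q_j$.

Finally, $\kappa_0=1/(20480\Delta)$. With \eqref{good:eq}, the expected welfare is
at least
\[
\frac12\cdot\frac14\cdot\frac3{16}\cdot\frac{\OPT}{20480\Delta}
\ge\frac{\OPT}{10^6\Delta}.\qedhere
\]
\end{proof}

\section{Incentives and online implementation}\label{impl:sec}

\begin{proof}[Proof of Theorem~\ref{main:thm}]
Lemma~\ref{gs:lemma} and Theorem~\ref{general:thm} give ratio $10^8$.

\emph{Incentives.} Fix all random choices. A sampled bidder has utility zero in
every outcome, so answering truthfully is obviously dominant. Any other bidder
moves at most once. That move determines her bundle and payment, so choosing a
utility-maximizing option is obviously dominant. She may always buy nothing, and
prices are nonnegative.

\emph{Complexity.} Because of Step 3(b) and (E1), only the $O(\log 2m)$ grid prices
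below $V$ can be wanted. For each simulated market we maintain $m$ runs, one for
each withdrawn item. A bidder in $S_t$ thus evaluates her envelope
$O(mL_t\log 2m)$ times. By Lemma~\ref{param:lemma},
$L_t\le2^{20T^2}=m^{o(1)}$. Each evaluation takes $O(m^2)$ value queries. All runs
advance one bidder at a time, so each bidder can answer all her queries in a single
visit.

\emph{Random order.} Draw the sizes of $S_*,S_T,\dots,S_1,N_0$ from their joint
distribution, and fill these sets with consecutive arrivals. To see that the
analysis applies, draw the sets as in Algorithm~\ref{mech:alg}, together with an
independent uniform order $\sigma$ of $N$. List the sets one after another, each in
the order $\sigma$. Given the sizes, this list is a uniform permutation. The
algorithm uses $\sigma$ only within each set. So the online mechanism has the same
distribution of outcomes as Algorithm~\ref{mech:alg} with order $\sigma$. Colors
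and access bits are drawn as bidders arrive.

\emph{Single sample.} We use the reduction of Azar, Kleinberg, and Weinberg
\cite{AKW14}. For each bidder in $S_*,S_T,\dots,S_1$, use her sample in place of
her report, and offer her nothing when she arrives. The market can then be drawn
before the first arrival. These samples, together with the actual valuations of the
other bidders, form a profile that has the original product distribution and is
independent of the partition into sets. Theorem~\ref{general:thm} applies to that
profile.
\end{proof}

For GS bidders the welfare guarantee need not rely on a prescribed tie-breaking
rule. Nothing so far requires different items to share a grid. If item $j$ uses the
grid $u_jP$, where the $u_j$ are independent and uniform in $[1/2,1]$, then the
proof is unchanged. Almost surely, every menu then has a unique utility-maximizing
bundle.

\section{Extension: Concave functions of additive valuations}\label{concave:sec}

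Let $v(S)=\varphi(w(S))$, where $w(S)=\sum_{j\in S}w_j$ with $w_j\ge0$, and
$\varphi$ is concave and nondecreasing on $[0,\infty)$ with $\varphi(0)=0$. Both
$w$ and $\varphi$ are private. These valuations are submodular. Already for
$\varphi(y)=\min\{B,y\}$ they cannot in general be approximated within a constant
factor by GS valuations \cite{DFF21}. Their demand violates (E2), but we show that
it fits inside a slightly larger set that satisfies it.

\begin{theorem}\label{concave:thm}
Every valuation $\varphi(w(S))$ as above has $35$-envelopes.
\end{theorem}

Consequently the constant ratio, the incentive properties, and the online versions
in Theorem~\ref{main:thm} hold for any mixture of such bidders and GS bidders.

We use the following fact, familiar from packing with divisible sizes
\cite{CGJ87}. If $x\in P$, and some grid prices are each at most $x$ and sum to at
least $x$, then a subset of them sums to exactly $x$. To find the subset, add the
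prices in decreasing order.

\subsection{The envelope}

Given a menu, discard the items with $p_j\ge v(\{j\})$. Order the rest by
increasing $p_j/w_j$, breaking ties by index, and denote this order by $\prec$. The
set $C(R)$ is the union of the following components.
\begin{itemize}
\item The \emph{frontier} consists of the undominated items. Here $u$
\emph{dominates} $j$ if $u\prec j$, $p_u\le p_j$, and $w_u\ge w_j$.
\item There is a \emph{scan} for each power of two $B$ between the smallest
positive weight and $2w(M)$. Put
\[
\lambda_B=\frac{\varphi(B/2)-\varphi(B/4)}{B/4},\qquad s_k=B/2^k .
\]
The scan passes once, in the order $\prec$, over the items with
$p_j<\lambda_Bw_j$. It starts in phase $0$. In phase $k$ it selects the items of
weight at most $s_k$ and skips the others. When the weight selected in phase $k$
reaches at least $3s_k$, it moves to phase $k+1$.
\end{itemize}
Phase $k$ selects weight less than $4s_k$, so a scan selects weight less than
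$8B$.

\subsection{Proof of Theorem~\ref{concave:thm}}

\paragraph{Conditions (E2) and (E3).}
It suffices to check these for each component. For the frontier, neither removing
other items nor lowering $p_j$ creates an item that dominates $j$. Condition (E3)
holds because domination is transitive.

The state of a scan is the pair consisting of its phase and the weight selected in
that phase, ordered lexicographically. Processing an item never decreases the
state, and it preserves the weak order between two states. Removing other items or
lowering $p_j$ shrinks the set of items processed before $j$. The phase at $j$'s
turn is then no larger, which gives (E2). Unselected items do not change the state,
which gives (E3).

\paragraph{Condition (E1).}
Consider the utility-maximizing bundles of minimum price. Every item $j$ of such a
bundle $S$ satisfies $p_j<v(S)-v(S\setminus\{j\})$, so it is not discarded. Among
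these bundles let $S$ be the lexicographically first, preferring bundles that
contain items earlier in $\prec$. We may assume $S\ne\emptyset$. By this choice,
there is no \emph{exchange} of the following kind: a nonempty $Y\subseteq S$ is
replaced by items $U$ outside $S$ that precede all of $Y$, with $p(U)\le p(Y)$ and
$w(U)\ge w(Y)$.

Let $h$ be the heaviest item of $S$, taking the earliest one in case of ties. No
item of $S$ dominates $h$. No item outside $S$ does, since that would give an
exchange. So $h$ is on the frontier.

Suppose $Y_0=S\setminus\{h\}$ is nonempty, and take the scan with
$B/2<w(Y_0)\le B$. Each $j\in Y_0$ has $w(S\setminus\{j\})\ge w(Y_0)>B/2$. By
concavity,
\[
p_j<v(S)-v(S\setminus\{j\})\le\lambda_Bw_j,
\]
so the scan passes over $j$. Let $Y_k$ be the items of $Y_0$ not yet processed when
phase $k$ starts. We claim that $w(Y_k)\le2s_k$ and that every item of $Y_k$ has
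weight at most $s_k$. The claim implies that the scan selects all of $Y_0$.

The claim holds for $k=0$. Suppose it holds for $k$, and that phase $k$ ends with
$Y_{k+1}\ne\emptyset$. Let $U$ be the items selected in phase $k$ that are not in
$S$. They all precede $Y_{k+1}$. Item $h$ contributes at most $s_k$ to this phase,
so
\[
w(U)\ge3s_k-s_k-w(Y_k\setminus Y_{k+1})\ge w(Y_{k+1}).
\]
Let $j$ be a most expensive item of $Y_{k+1}$. If every item of $U$ cost at most
$p_j$, we could exchange $j$ for $U$ when $p(U)\le p_j$, and otherwise for a subset
of $U$ of price exactly $p_j$. Hence some $u\in U$ has $p_u\ge2p_j$. If
$p(Y_{k+1})\ge p_u$, we could exchange a subset of $Y_{k+1}$ of price exactly $p_u$
for $u$. Hence $p(Y_{k+1})<p_u$. Items of $Y_{k+1}$ have no more weight per unit
price than $u$. Therefore $w(Y_{k+1})<w_u\le2s_{k+1}$, and each of these items has
weight at most $w_u/2\le s_{k+1}$. This proves the claim.

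\paragraph{Condition (E4).}
Assume $C(R)\neq\emptyset$, and let $y=w(C(R))$. Assign each $j\in C(R)$ to a
component that selects it at price $b_j(R)$. By (E2) for that component, it also
selects $j$ at price $p_j$.

An item assigned to scan $B$ has $b_j(R)<\lambda_Bw_j$. The scans with $B\le2y$
therefore contribute at most
\[
\sum_{B\le2y}8B\lambda_B
=32\sum_{B\le2y}\bigl(\varphi(B/2)-\varphi(B/4)\bigr)\le32\varphi(y).
\]
For $B>2y$, concavity gives $\lambda_B\le\varphi(y)/y$. These scans together
contribute at most $\varphi(y)$.

The frontier items $j_1,\dots,j_r$ can be listed with strictly increasing prices
and weights. For $s<r$, item $j_s$ is dominated by $j_{s+1}$ once its price reaches
$p_{j_{s+1}}$. If it is assigned to the frontier, it thus contributes at most
$p_{j_{s+1}}/2$. These amounts sum to at most $p_{j_r}<v(\{j_r\})$. Item $j_r$
contributes less than $v(\{j_r\})\le\varphi(y)$. So the frontier contributes at
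most $2\varphi(y)$, and the total is at most $35\varphi(y)=35\,v(C(R))$.
\hfill$\square$

\section{Conclusion}\label{conclu:sec}

For gross substitutes bidders, prices learned from a constant fraction of the
bidders recover a constant fraction of the optimal welfare. Obvious
strategy-proofness therefore costs only a constant factor for this class, as does
truthfulness in the random-order and single-sample models.

Our constant is far from the lower bound of $8/7$, and the optimal value remains
open. Our proof uses random access sets and needs the arrival order to be known or
random. We do not know whether anonymous offers suffice, or whether the same
guarantee holds for an unknown adversarial order.

\end{document}
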